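\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,hyperref}
\numberwithin{equation}{subsection}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{hypothesis}[equation]{Hypothesis}
\newtheorem{defn}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\frakC}{\mathfrak{C}}
\newcommand{\frakD}{\mathfrak{D}}
\newcommand{\frakU}{\mathfrak{U}}
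\newcommand{\frakV}{\mathfrak{V}}
\newcommand{\frakX}{\mathfrak{X}}
\newcommand{\frako}{\mathfrak{o}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ana}{an}
\DeclareMathOperator{\dR}{dR}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\st}{st}

\begin{document}

\title{Monodromy of de Rham local systems on algebraic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a $p$-adic monodromy theorem for an arbitrary algebraic variety over a finite extension of $\QQ_p$: for each rank, there is a single finite cover on which all de Rham $\ZZ_p$-local systems of that rank are semistable at all closed points. On a smooth variety, this can be achieved Zariski locally with a finite \'etale cover. If the variety has good reduction and the rank is at most $p-2$, it can be achieved with a global finite \'etale cover, as conjectured by Liu and Zhu. The main step is a logarithmic form of the relative $p$-adic monodromy theorem.
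\end{abstract}

\maketitle

Let $K$ be a finite extension of $\QQ_p$ and let $X$ be a variety over $K$. For $\ell \neq p$, Grothendieck's monodromy theorem holds uniformly on $X$: a $\ZZ_\ell$-local system which is trivial modulo $\ell^2$ has unipotent inertia at every closed point. For $\ell = p$, Berger \cite{berger} used $p$-adic differential equations to show that every de Rham representation of $G_K$ is potentially semistable, but the required extension of $K$ is not given by a level structure. Liu and Zhu \cite[Remark~1.4]{liu-zhu} conjectured that a de Rham local system nonetheless becomes semistable at all classical points of some finite \'etale cover.

Work on this conjecture has concentrated on its analytic local form. Shimizu \cite{shimizu} proved that form near a classical point. Kedlaya \cite[\S 3.2]{kedlaya} formulated it near an arbitrary point of a smooth adic space, and approached it using differential equations in families. Diao, Moon, and Yao \cite{dmy} pointed out a gap in that argument and proved the statement for curves; they deduced that on a smooth projective curve, a finite (possibly ramified) cover suffices. Du \cite{du} then proved the local statement in all dimensions. These results can be globalized only over a quasicompact space. They give no control over points of an open variety which approach the boundary, such as the cusps of a Shimura variety or the degenerate fibers of a family.

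In this paper we supply that control. The central result (Theorem~\ref{T:log}) says that a de Rham local system with unipotent monodromy along a strict normal crossings divisor becomes semistable, at all points off the divisor, on an \'etale covering of the \emph{ambient} space. The proof applies Du's theorem only to the nearby cycles and to one slice parallel to the boundary. The region in between is filled in one punctured disc at a time, by applying the purity theorem of \cite{dlms} on Kummer covers whose degree is prime to the order of inertia. We give three applications.

The first is a monodromy theorem for all algebraic varieties (Theorem~\ref{T:algebraic}). For any variety $X$ over $K$ and any $r$, there is a finite surjective morphism $Y \to X$ such that \emph{every} de Rham $\ZZ_p$-local system of rank $r$ on $X$ is semistable at \emph{every} closed point of $Y$. No bound is placed on the Hodge--Tate weights. If $X$ is smooth, then Zariski locally on $X$ one may take $Y \to X$ to be finite \'etale. The uniformity in the local system rests on theorems of Berger--Colmez \cite{berger-colmez} and Petrov \cite{petrov}.

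The second is the conjecture of Liu and Zhu itself, in any dimension, when $X$ is the complement of a relative normal crossings divisor in a smooth proper scheme over the integers of $K$ and $r \leq p-2$ (Theorem~\ref{T:good}). In particular, for any smooth variety over a number field and any rank, the conjecture holds for $\ZZ_p$-local systems at all but finitely many places. We do not prove the conjecture in general; see Remark~\ref{R:limits}.

The third concerns a local system on a smooth variety over a number field which is de Rham above $p$. Zariski locally, there is a finite \'etale cover on which all of its specializations are semistable at all finite places simultaneously (Corollary~\ref{C:number field}).

\section{Local systems on circles and punctured discs}

In this section, we recall the results from $p$-adic Hodge theory that we need, then prove a criterion for semistability on a punctured disc.

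\subsection{Preliminaries}

\begin{defn}
Throughout, $K$ is a finite extension of $\QQ_p$ with valuation ring $\frako_K$, residue field $k$, uniformizer $\pi$, absolute Galois group $G_K$, and inertia group $I_K$. The symbols $K', K'', K_1$ denote finite extensions of $K$. We write $E$ for a finite extension of $\QQ_p$ used as a coefficient field.

A \emph{variety} is a separated scheme of finite type over a field. We regard rigid spaces as adic spaces, so a \emph{point} need not be classical. Formal schemes are $p$-adic, flat, and topologically of finite type over $\frako_K$, and $\frakX_\eta$ denotes the generic fiber of $\frakX$. We write $\Delta$ and $\Delta^\circ$ for the closed and open unit discs.
\end{defn}

\begin{defn}
Let $V$ be a de Rham representation of $G_K$. By \cite{berger}, $V$ becomes semistable over a finite Galois extension $K'$. The \emph{inertial type} of $V$ is the action of $I_K$ on $D_{\st}(V|_{G_{K'}})$, taken up to extension of scalars \cite{fontaine}. It has finite image, is additive in exact sequences of de Rham representations, and is compatible with restriction to finite extensions of $K$. It is trivial if and only if $V$ is semistable. In particular, semistability may be checked after an unramified extension; we do this without comment.
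\end{defn}

The following lemma is a familiar variant of Minkowski's bound.

\begin{lemma} \label{L:minkowski}
Fix a positive integer $r$.
\begin{enumerate}
\item[(a)] If $r < [E(\mu_p):E]$, then the inertial type of any de Rham $E$-representation of dimension $r$ has image of order prime to $p$.
\item[(b)] There is a finite extension $K^{(r)}$ of $K$ over which every de Rham $\QQ_p$-representation of $G_K$ of dimension $r$ becomes semistable.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $K'_0$ be the maximal unramified subfield of $K'$. The module $D_{\st}(V|_{G_{K'}})$ is free of rank $r$ over $K'_0 \otimes_{\QQ_p} E$, and each $g \in I_K$ commutes with its bijective Frobenius. Hence the characteristic polynomial of $g$ lies in $E[T]$, and its roots are roots of unity of degree at most $r$ over $E$. This proves (a).

For $E = \QQ_p$, it follows that the image of the inertial type has bounded exponent. By Burnside's theorem, its order is at most some $M = M(p,r)$. The kernel $J$ is normal in $G_K$, and $G_K/J \to \widehat{\ZZ}$ admits a section. The fixed field of this section has degree at most $M$ over $K$ and has inertia group $J$. We may thus take $K^{(r)}$ to be the compositum of the finitely many extensions of $K$ of degree at most $M$.
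\end{proof}

\begin{theorem}[Berger--Colmez] \label{T:BC}
Let $S$ be a reduced affinoid over $\QQ_p$, and let $V$ be a finite projective $\calO(S)$-module with a continuous linear action of $G_K$.
\begin{enumerate}
\item[(a)] For $a \leq b$, the classical points $s$ for which $V_s$ is de Rham with Hodge--Tate weights in $[a,b]$ are the classical points of a Zariski closed subspace of $S$.
\item[(b)] Suppose that $S$ is connected and that $V_s$ is de Rham for every classical point $s$. If one $V_s$ is semistable, then all of them are.
\end{enumerate}
\end{theorem}
\begin{proof}
Part (a) is \cite[Th\'eor\`eme~B]{berger-colmez}; see \cite[\S 5]{bellovin} for projective modules. In (b), the coefficients of the Sen polynomial are analytic functions taking integer values at all classical points. They are therefore locally constant, so the weights are bounded. By \cite[Th\'eor\`eme~C]{berger-colmez} or \cite[Theorem~5.3.3]{bellovin}, there is a finite Galois extension $K'$ over which all of the $V_s$ are semistable, and $D_{\st}(V|_{G_{K'}})$ is locally free and compatible with specialization. Its $I_K$-invariants form a direct summand, whose rank is locally constant.
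\end{proof}

\begin{defn} \label{D:parameter}
Let $\Pi$ be a topologically finitely generated profinite group. There are finitely many continuous homomorphisms $\Pi \to \GL_r(\FF_p)$, and the framed deformation ring of each is a quotient of some $\ZZ_p[[x_1,\dots,x_n]]$. Let $S(\Pi,r)$ be the disjoint union of the reduced affinoids $|x_1|,\dots,|x_n| \leq |p|$ in the generic fibers of these rings. It carries a continuous representation of $\Pi$. Every continuous homomorphism $\Pi \to \GL_r(\ZZ_p)$ is the specialization at a $\QQ_p$-point, which depends continuously on the homomorphism.

This applies to $\Pi = G_K$. It also applies to the \'etale fundamental group of a geometrically connected $K$-variety, as the geometric fundamental group is topologically finitely generated.
\end{defn}

\begin{cor} \label{C:limit}
Let $T, T_1, T_2, \dots$ be representations of $G_K$ on finite free $\ZZ_p$-modules such that for each $j$, we have $T_i/p^j \cong T/p^j$ for $i \gg 0$. Suppose that the $T_i[1/p]$ are de Rham with Hodge--Tate weights in a fixed interval. Then $T[1/p]$ is de Rham. If it is semistable, then so is $T_i[1/p]$ for $i \gg 0$.
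\end{cor}
\begin{proof}
For suitable bases, the $T_i$ define points $s_i$ of $S(G_K,r)$ converging to a point $s$ defined by $T$. The closed subspace given by Theorem~\ref{T:BC}(a) contains the $s_i$, hence also $s$. For $i \gg 0$, the points $s_i$ and $s$ lie in the same connected component of this subspace, so Theorem~\ref{T:BC}(b) applies.
\end{proof}

\subsection{Semistable local systems}

\begin{defn}
Let $X$ be a rigid space or variety over $K$. By a \emph{local system} on $X$, we mean an \'etale local system $L$ of finite free $\frako_E$-modules; we regard it as a $\ZZ_p$-local system whenever convenient. For $y \in X(K')$, let $L_y$ be the resulting representation of $G_{K'}$. We say that $L$ is \emph{semistable at $y$} if $L_y[1/p]$ is semistable, and that $L$ is \emph{pointwise semistable} if this holds for all $K'$ and all $y$. We define \emph{de Rham} local systems by the same pointwise condition, and we keep the name $L$ for pullbacks of $L$.

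We use the following results of Liu--Zhu \cite{liu-zhu}. If $X$ is smooth and geometrically connected and $L$ is de Rham at one classical point, then $L$ is de Rham. In this case, the Hodge--Tate weights are constant, and $L$ is associated to a vector bundle with integrable connection $D_{\dR}(L)$, whose formation commutes with pullback and with finite extension of $K$.
\end{defn}

\begin{theorem}[Du] \label{T:du}
Let $L$ be a de Rham local system on a smooth rigid space $X$ over $K$. Then every point of $X$ has an open neighborhood $N$ admitting a finite \'etale surjection $V \to N$ such that $L$ is pointwise semistable on $V$.
\end{theorem}
\begin{proof}
See \cite[Theorem~1.4]{du}, or \cite[Theorem~5.1]{dmy} for curves.
\end{proof}

\begin{theorem}[Guo--Yang, Du--Liu--Moon--Shimizu] \label{T:purity}
Let $\frakX$ be a semistable formal scheme over $\frako_K$ and let $L$ be a local system on $\frakX_\eta$. The following are equivalent.
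\begin{enumerate}
\item[(a)] $L$ is pointwise semistable.
\item[(b)] $L$ is associated to an $F$-isocrystal on the logarithmic special fiber of $\frakX$.
\item[(c)] $L$ is semistable at each Shilov point, i.e., at each point of $\frakX_\eta$ specializing to a generic point of $\frakX_k$.
\end{enumerate}
\end{theorem}
\begin{proof}
See \cite[Theorem~1.1]{guo-yang} for the equivalence of (a) and (b), and \cite[Theorem~1.1]{dlms} for that of (b) and (c).
\end{proof}

\begin{cor} \label{C:purity}
With notation as in Theorem~\ref{T:purity}, let $\frakU$ be a dense open formal subscheme of $\frakX$. If $L$ is pointwise semistable on $\frakU_\eta$, then it is pointwise semistable on $\frakX_\eta$.
\end{cor}
\begin{proof}
The formal schemes $\frakU$ and $\frakX$ have the same Shilov points.
\end{proof}

\begin{lemma} \label{L:one point}
Let $\frakU$ be a smooth formal scheme with geometrically connected special fiber. Let $L$ be a local system on $\frakU_\eta$ which becomes pointwise semistable over a finite extension $K_1$ of $K$. If $L$ is semistable at one $K$-point, then $L$ is pointwise semistable.
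\end{lemma}
\begin{proof}
The hypotheses are stable under finite extension of $K$, so it suffices to check semistability at $K$-points. We may assume that $K_1/K$ is Galois and totally ramified, with group $I$. By Theorem~\ref{T:purity}, $L_{K_1}$ is associated to a logarithmic $F$-isocrystal. We use the basic properties of this association (see \cite[\S 4]{guo-yang}, \cite[\S 3]{dlms}): the isocrystal is determined functorially by the local system, it is compatible with pullback, and over a point it recovers $D_{\st}$. In particular, it is $I$-equivariant.

Since $\frakU$ is smooth, the logarithmic structure on $\frakU_k$ is pulled back from the closed point of $\Spec \frako_{K_1}$. Passing to the Teichm\"uller lift of this logarithmic point to $W(k)$, we obtain an ordinary isocrystal $\calE$ on $\frakU_k$, with an action of $I$ covering the identity. For $x \in \frakU(\frako_K)$, the induced $\frako_{K_1}$-point is $I$-equivariant. Hence the fiber of $\calE$ at the reduction of $x$ is $D_{\st}(L_x[1/p]|_{G_{K_1}})$, with its action of $I$. The direct summand $\calE^I$ has constant rank and fills out one fiber of $\calE$, so it equals $\calE$.
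\end{proof}

\subsection{Circles}

Let $C$ be the circle $|z| = 1$ over $K$. By a \emph{residue disc} of $C$, we mean a disc $|z-a| < 1$ in $C_{K'}$ with $a \in C(K')$.

\begin{theorem}[Shimizu] \label{T:shimizu}
Let $L$ be a de Rham local system on $C$ for which the connection $D_{\dR}(L)$ is trivial. Then $L$ becomes pointwise semistable over a finite extension of $K$.
\end{theorem}
\begin{proof}
The hypothesis says that $L$ is horizontal de Rham. By the main theorem of \cite{shimizu}, it becomes horizontal semistable, and in particular pointwise semistable, over a finite extension of $K$.
\end{proof}

\begin{prop} \label{P:circle}
Let $L$ be a de Rham local system on $C$ such that $D_{\dR}(L)$ is trivial on every residue disc. If $L$ is semistable at one $K$-point, then $L$ is pointwise semistable.
\end{prop}
\begin{proof}
We first check that if $x,y \in C(K')$ are distinct points of one residue disc and $L$ is semistable at $x$, then $L$ is semistable at $y$. After an unramified extension of $K'$, there is $c \in K'$ with $|x-c| = |y-c| = |x-y|$. The circle $|z-c| = |x-y|$ is isomorphic to $C_{K'}$ and contains $x$ and $y$, and the connection is trivial on it. We may thus apply Theorem~\ref{T:shimizu} and Lemma~\ref{L:one point}.

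Now apply Theorem~\ref{T:du} at the Gauss point of $C$ to obtain $V \to N$. We may take $N = \frakU_\eta$ for a dense open $\frakU$ in $\Spf \frako_K\langle z^{\pm 1} \rangle$. By the reduced fiber theorem \cite{blr}, there is a finite extension $K_1$ such that $\frakV = \Spf \calO(V_{K_1})^\circ$ has geometrically reduced special fiber. This formal curve is finite and surjective over $\frakU_{\frako_{K_1}}$, and after shrinking $\frakU$ it is smooth.

Take $y \in N(K')$ with $K' \supseteq K_1$. After an unramified extension of $K'$, the reduction of $y$ lifts to a rational point of the special fiber of $\frakV$, which in turn lifts to a $K'$-point of $V$. The image of that point lies in the residue disc of $y$, and $L$ is semistable there. By the first paragraph, $L$ is semistable at $y$. Hence $L$ is pointwise semistable on $N_{K_1}$, and by Corollary~\ref{C:purity} also on $C_{K_1}$. We conclude by Lemma~\ref{L:one point}.
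\end{proof}

\subsection{Nearby cycles}

\begin{defn} \label{D:nearby}
Let $\overline{X}$ be a smooth quasicompact rigid space over $K$. Let $z_1,\dots,z_m$ be functions cutting out smooth divisors which meet transversely, with union $D$. Let $L$ be a local system on $\overline{X} \setminus D$. By the rigid Abhyankar lemma \cite[\S 4.2, \S 6.3]{dllz-found}, for each $j$ there is an $n$ such that the pullback of $L/p^j$ to
\[
\overline{X}[z_1^{1/n},\dots,z_m^{1/n}]
\]
extends, uniquely and $\mu_n^m$-equivariantly, across the boundary. The $i$-th factor of $\mu_n^m$ acts on the restriction of this extension to the divisor $z_i^{1/n} = 0$. In the limit over $j$, we obtain an action of $\widehat{\ZZ}(1)$, called the \emph{monodromy} along $z_i = 0$. Its characteristic polynomials are locally constant along the divisor, and it is quasi-unipotent by Grothendieck's argument \cite[Appendix]{serre-tate}. We say that $L$ has \emph{unipotent monodromy} if these actions are unipotent for all $i$. This condition is local, so it makes sense for any normal crossings divisor.

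Restricting the extension to $z_m^{1/n} = 0$, descending along $\mu_n^{m-1}$, and taking the limit over $j$ yields a local system $\Psi L$ on the locus $z_m = 0$, $z_1 \cdots z_{m-1} \neq 0$. We call it the \emph{nearby cycles} of $L$ with respect to $z_m$. It has the same rank as $L$. Its formation commutes with extension of $K$ and with restriction to curves transverse to $z_m = 0$. If $L$ has unipotent monodromy, then so does $\Psi L$ along the remaining divisors, because its monodromy operators are restrictions of those of $L$.
\end{defn}

\begin{lemma} \label{L:nearby}
Let $L$ be a de Rham local system on a punctured disc over $K$ centered at $z=0$.
\begin{enumerate}
\item[(a)] The representation $\Psi L$ of $G_K$ is de Rham.
\item[(b)] If $L$ has unipotent monodromy and $\Psi L$ is semistable, then $L$ is semistable at the point $z = \pi^{i!+1}$ for all $i \gg 0$.
\end{enumerate}
\end{lemma}
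\begin{proof}
The group $\widehat{\ZZ}(1) \rtimes G_K$ acts on $\Psi L$. For $a \in K^\times$, let $\Psi_a$ be the representation of $G_K$ obtained from the section defined by a Kummer cocycle of $a$; thus $\Psi_1 = \Psi L$.

Fix $j$, and choose $n$ as in Definition~\ref{D:nearby}. On a small enough disc around $z^{1/n} = 0$, the extension of $L/p^j$ is $\mu_n$-equivariantly isomorphic to the pullback of its fiber at the origin. Consequently,
\[
L_a/p^j \cong \Psi_a/p^j \qquad (a \in K^\times,\ |a| \text{ sufficiently small}),
\]
and the right side depends only on the class of $a$ modulo $n$-th powers. Thus in the sense of Corollary~\ref{C:limit}, the representations $L_{\pi^{i!}}$ converge to $\Psi_1$, and the representations $L_{\pi^{i!+1}}$ converge to $\Psi_\pi$. Since the Hodge--Tate weights of $L$ are constant, both $\Psi_1$ and $\Psi_\pi$ are de Rham. This proves (a).

If the monodromy is unipotent, then $\Psi L[1/p]$ has a filtration stable under $\widehat{\ZZ}(1) \rtimes G_K$ on whose graded pieces $\widehat{\ZZ}(1)$ acts trivially. Hence $\Psi_1$ and $\Psi_\pi$ have the same graded pieces, and so the same inertial type. In the situation of (b), $\Psi_\pi$ is therefore semistable, and we apply Corollary~\ref{C:limit} again.
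\end{proof}

By restricting to transverse curves, we see that in the setting of Definition~\ref{D:nearby}, $\Psi L$ is de Rham whenever $L$ is.

\begin{lemma} \label{L:fuchs}
Let $Z$ be a smooth affinoid with a strict normal crossings divisor $D_Z$. Let $L$ be a de Rham local system on $(Z \setminus D_Z) \times (\Delta \setminus \{0\})$ with unipotent monodromy. Then there exists $\epsilon > 0$ such that for all $y \in (Z \setminus D_Z)(K')$ and all $a \in K'$ with $0 < |a| \leq \epsilon$, the connection $D_{\dR}(L)$ is trivial on the disc $\{y\} \times \{|z-a| < |a|\}$.
\end{lemma}
\begin{proof}
By \cite[Theorem~3.2.12]{dllz-rh}, $D_{\dR}(L)$ extends to a vector bundle $\calM$ on $Z \times \Delta$ with a logarithmic connection having nilpotent residues. We run the classical argument of Fuchs with parameters. Let $\calM_0$ be the restriction of $\calM$ to $z=0$. After shrinking the disc, we may identify the bundle $\calM$ with the pullback of $\calM_0$. The connection in the direction $z\partial_z$ is then
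\[
z \partial_z + \sum_{n \geq 0} G_n z^n, \qquad G_n \in \End(\calM_0),
\]
where $G_0$ is nilpotent and $\|G_n\| \leq c^n$ for $n \geq 1$ and some constant $c$. Put $U_0 = 1$, and define $U_n$ by
\[
(n + \ad G_0) U_n = -\sum_{j=1}^n G_j U_{n-j}.
\]
Since $\ad G_0$ is nilpotent, there are constants $c', h \geq 1$ with $\|(n + \ad G_0)^{-1}\| \leq c' |n|^{-h}$. By induction, $\|U_n\| \leq (cc')^n |n!|^{-h}$. Hence $\sum_n U_n z^n$ converges and is invertible on $Z \times \{|z| \leq \epsilon\}$ for some $\epsilon > 0$. It transforms the operator into $z \partial_z + G_0$. On the disc in the statement, a fundamental solution is then given by $\exp(-G_0(y) \log(z/a))$, which is a polynomial in $\log(z/a)$.
\end{proof}

\subsection{Filling in a punctured disc}

We now prove the key statement. It involves no extension of $K$, which is what will allow us to apply it to all fibers of a family at once.

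\begin{prop} \label{P:fill}
Let $\frakC \to \Spf \frako_K \langle z \rangle$ be an \'etale morphism of formal schemes such that $z$ vanishes at exactly one point of $\frakC_k$, and this point is $k$-rational. Let $L$ be a de Rham local system on $\frakC_\eta \setminus \{z = 0\}$ with unipotent monodromy. Suppose that:
\begin{enumerate}
\item[(a)] $L$ is pointwise semistable on the locus $|z| = 1$;
\item[(b)] $\Psi L$ is semistable.
\end{enumerate}
Then $L$ is pointwise semistable.
\end{prop}
\begin{proof}
The function $z$ identifies the locus $|z| < 1$ in $\frakC_\eta$ with $\Delta^\circ$. Take $a \in K'$ with $0 < |a| < 1$, and let $M$ be the order of the image of the inertial type of $L_a$. We must show that $M = 1$.

Put $n = i!+1$. For $i$ large, $n$ is prime to $pM$ and $|\pi|^n \leq |a|$. By Lemma~\ref{L:nearby}, we may also ensure that $L$ is semistable at the $K$-point $z = \pi^n$. By Lemma~\ref{L:fuchs} with $Z$ a point, we may ensure that $D_{\dR}(L)$ is trivial on the residue discs of the circle $|z| = |\pi|^n$. Proposition~\ref{P:circle} then shows that $L$ is pointwise semistable on this circle.

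Using the substitution $z = w^n$, form
\[
\frakC_n = \frakC \times_{\Spf \frako_K \langle z \rangle} \Spf \frako_K \langle w,w' \rangle/(ww' - \pi).
\]
This is \'etale over the second factor, so it is semistable over $\frako_K$. The locus where $w$ or $w'$ is invertible is a dense open formal subscheme. Its generic fiber maps into the union of the loci $|z| = 1$ and $|z| = |\pi|^n$, where $L$ is pointwise semistable. By Corollary~\ref{C:purity}, $L$ is pointwise semistable on $\frakC_{n,\eta}$.

Since $|\pi| \leq |a|^{1/n} \leq 1$, the point $a$ lifts to a point of $\frakC_{n,\eta}$ over $K'(a^{1/n})$. Thus $L_a$ becomes semistable over this field. As $p \nmid n$, its ramification index over $K'$ divides $n$. Hence $M$ divides $n$, and so $M=1$.
\end{proof}

\section{Local systems along a boundary divisor}

In this section, we apply Proposition~\ref{P:fill} fiberwise to remove the components of a boundary divisor one at a time.

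\subsection{The logarithmic monodromy theorem}

\begin{theorem} \label{T:log}
Let $\overline{X}$ be a smooth rigid space over $K$, let $D$ be a strict normal crossings divisor on $\overline{X}$, and let $L$ be a de Rham local system on $\overline{X} \setminus D$ with unipotent monodromy. Then every point $x \in \overline{X}$ lies in the image of an \'etale morphism $f\colon W \to \overline{X}$ such that $L$ is pointwise semistable on $W \setminus f^{-1}(D)$.
\end{theorem}
\begin{proof}
We induct on the number $m$ of components of $D$ containing $x$. The case $m=0$ is Theorem~\ref{T:du}. For $m>0$, Kiehl's tubular neighborhood theorem \cite[Theorem~1.18]{kiehl} allows us to assume that $\overline{X} = B \times \Delta^m$ for a smooth affinoid $B$, that $D$ is given by $z_1 \cdots z_m = 0$, and that $x \in B \times \{0\}$. Write $\overline{X} = Z \times \Delta$ with $Z = B \times \Delta^{m-1}$, and let $D_Z$ be the divisor $z_1 \cdots z_{m-1} = 0$ on $Z$. After shrinking the last disc and rescaling $z_m$ by a power of $\pi$, we may assume that Lemma~\ref{L:fuchs} holds with $\epsilon = 1$.

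The local system $L|_{z_m = 1} \oplus \Psi L$ on $Z \setminus D_Z$ is de Rham with unipotent monodromy. By the induction hypothesis, it becomes pointwise semistable away from $D_Z$ on some \'etale $W' \to Z$ whose image contains $x$. Put $W = W' \times \Delta$.

Let $y$ be a $K'$-point of $W'$ not lying over $D_Z$, and restrict $L$ to the punctured disc $\{y\} \times (\Delta \setminus \{0\})$ over $K'$. This restriction is semistable at $z_m = 1$, so by Proposition~\ref{P:circle} it is pointwise semistable on $|z_m| = 1$. Its nearby cycles are $(\Psi L)_y$, which is semistable. By Proposition~\ref{P:fill} applied over $K'$, it is pointwise semistable on the whole punctured disc. Since $K'$ and $y$ were arbitrary, this proves the claim.
\end{proof}

\begin{remark}
The monodromy is always quasi-unipotent. Hence for an arbitrary de Rham local system on $\overline{X} \setminus D$, the theorem applies locally after extracting roots of $z_1,\dots,z_m$. That is, every such local system becomes pointwise semistable on a Kummer \'etale covering of $(\overline{X}, D)$.
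\end{remark}

\subsection{Local systems of small rank}
\label{subsec:small}

When the rank is too small to allow wild inertia and the reduction is good, the covering can be taken to be an extension of the base field.

\begin{hypothesis}
Throughout \S\ref{subsec:small}, all local systems have coefficients in $\frako_E$ and rank $r < [E(\mu_p):E]$. For $E$ unramified over $\QQ_p$, this means that $r \leq p-2$.
\end{hypothesis}

\begin{lemma} \label{L:interior}
Let $\frakX$ be a smooth formal scheme and let $L$ be a de Rham local system on $\frakX_\eta$. Then $L$ becomes pointwise semistable over a finite extension of $K$.
\end{lemma}
\begin{proof}
We may assume that $\frakX$ is connected, with Shilov point $\xi$. The completed residue field $\calH(\xi)$ is discretely valued with uniformizer $\pi$. The generic fibers of the dense opens $\frakU \subseteq \frakX$ form a neighborhood basis of $\xi$, and germs at $\xi$ of finite \'etale covers correspond to finite \'etale $\calH(\xi)$-algebras. By Theorem~\ref{T:du}, there is thus a finite Galois extension of $\calH(\xi)$ which spreads out to a Galois cover $V \to \frakU_\eta$ on which $L$ is pointwise semistable.

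Let $P$ be the wild inertia subgroup of its Galois group; this is a $p$-group. The fixed field of $P$ is tamely ramified, so it is contained in $H(\pi^{1/e})$ for some $e$ and some finite unramified extension $H$ of $\calH(\xi)$. Put $K_1 = K(\pi^{1/e})$. After shrinking $\frakU$, the field $H$ arises from a finite \'etale surjection of formal schemes $\frakU' \to \frakU$, and the map $(\frakU'_\eta)_{K_1} \to \frakU_\eta$ factors through $V/P$.

Take $y \in \frakU_\eta(K')$ with $K' \supseteq K_1$. Over an unramified extension of $K'$, the point $y$ lifts to $\frakU'$, and hence to $V/P$. Over a further Galois extension of $p$-power degree, it lifts to $V$. So the inertial type of $L_y$ has image of $p$-power order, and by Lemma~\ref{L:minkowski}(a) it is trivial. We conclude by applying Corollary~\ref{C:purity} over $K_1$.
\end{proof}

\begin{theorem} \label{T:small}
Let $\frakX$ be a smooth formal scheme with a relative normal crossings divisor $\frakD$. Let $L$ be a de Rham local system on $\frakX_\eta \setminus \frakD_\eta$ with unipotent monodromy. Then $L$ becomes pointwise semistable over a finite extension of $K$.
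\end{theorem}
\begin{proof}
Points lift along an \'etale covering of $\frakX$ after unramified extensions. We may thus assume that $\frakX$ is \'etale over $\Spf \frako_K \langle z_1,\dots,z_d \rangle$, with $\frakD$ given by $z_1 \cdots z_m = 0$. We induct on $m$, the case $m=0$ being Lemma~\ref{L:interior}.

For $m>0$, apply the induction hypothesis to $L$ on the open formal subscheme where $z_m$ is invertible, and to $\Psi L$ on the closed formal subscheme $z_m = 0$. Let $K_1$ be an extension which works for both. It remains to treat a $K'$-point $y$ of $\frakX_\eta \setminus \frakD_\eta$ with $K' \supseteq K_1$ and $|z_m(y)| < 1$.

Let $\frakC \subseteq \frakX_{\frako_{K'}}$ be defined by $z_i = z_i(y)$ for all $i \neq m$; it is \'etale over $\Spf \frako_{K'} \langle z_m \rangle$. Remove from its special fiber all zeros of $z_m$ other than the reduction of $y$. Since $z_i(y) \neq 0$ for $i < m$, the generic fiber of $\frakC$ meets $\frakD_\eta$ only where $z_m=0$. By the choice of $K_1$, both hypotheses of Proposition~\ref{P:fill} hold on $\frakC$ over $K'$. Hence $L$ is semistable at $y$.
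\end{proof}

\section{Applications}

We now pass to algebraic varieties. We first reduce the study of all local systems of a given rank to that of finitely many.

\subsection{Uniformity in the local system}

\begin{defn} \label{D:paths}
Let $X$ be a smooth geometrically connected variety over $K$, and fix $x \in X(K)$. Let $\Pi$ and $\Pi^g$ be the arithmetic and geometric fundamental groups based at $x$, so that $\Pi = \Pi^g \rtimes G_K$. For a continuous homomorphism $\rho\colon \Pi \to \GL_r(E)$, let $\calP_\rho \subseteq M_r(E)$ be the $E$-span of $\rho(\Pi^g)$. Let $\Pi$ act on it by
\begin{equation} \label{eq:action}
(\gamma \sigma) \cdot A = \rho(\gamma \sigma) A \rho(\sigma)^{-1} \qquad (\gamma \in \Pi^g,\ \sigma \in G_K).
\end{equation}
Write $\rho_x$ for the restriction of $\rho$ to $G_K$, inflated back to $\Pi$. There are $\Pi$-equivariant maps
\begin{equation} \label{eq:sandwich}
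\calP_\rho \hookrightarrow \rho \otimes \rho_x^\vee, \qquad \calP_\rho \otimes \rho_x \twoheadrightarrow \rho,
\end{equation}
the second being surjective because $1 \in \calP_\rho$.
\end{defn}

\begin{theorem}[Petrov] \label{T:petrov}
For every $\rho$ as in Definition~\ref{D:paths}, the representation $\calP_\rho$ is de Rham at every closed point of $X$.
\end{theorem}
\begin{proof}
By \cite[\S 8]{petrov}, every finite-dimensional $G_K$-stable space of functions on the pro-algebraic completion of $\Pi^g$ is de Rham. As a representation of $G_K$, $\calP_\rho$ is dual to the span of the matrix coefficients of $\rho|_{\Pi^g}$, which is such a space. Hence $\calP_\rho$ is de Rham at $x$, and so everywhere by \cite{liu-zhu}.
\end{proof}

\begin{prop} \label{P:test}
Let $X$ be a smooth variety over $K$ and let $r$ be a positive integer. Then there exist a finite extension $K'$ of $K$ and de Rham $\ZZ_p$-local systems $L_1,\dots,L_N$ of rank $r$ on $X_{K'}$ with the following property. For any $K'' \supseteq K'$ and any $y \in X(K'')$ at which $L_1,\dots,L_N$ are semistable, every de Rham $\ZZ_p$-local system of rank $r$ on $X$ is semistable at $y$.
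\end{prop}
\begin{proof}
After enlarging $K$ and treating the components of $X$ separately, we may set notation as in Definition~\ref{D:paths}. Let $S$ be an irreducible reduced closed subspace of $S(\Pi,r)$ (Definition~\ref{D:parameter}), and let $\rho$ be its representation of $\Pi$. Let $\calA \subseteq M_r(\calO(S))$ be the $\calO(S)$-span of $\rho(\Pi^g)$. This is a finite module on which $\Pi$ acts continuously by \eqref{eq:action}. There is a nonempty Zariski open subset $S^\circ$ of $S$ over which $M_r(\calO(S))/\calA$ is locally free. Over $S^\circ$, the module $\calA$ is locally free with fibers $\calP_{\rho_s}$. Moreover, $S^\circ$ is connected because $S$ is irreducible \cite[\S 2.2]{conrad}.

Fix any $y \in X(K'')$. By Theorem~\ref{T:petrov}, all of the $\calP_{\rho_s}$ are de Rham at $y$. Applying Theorem~\ref{T:BC}(b) on connected affinoid opens of $S^\circ$, we find that if $\calP_{\rho_s}$ is semistable at $y$ for one classical point $s \in S^\circ$, then the same holds for all of them.

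By noetherian induction, finitely many such subsets $S^\circ$ cover $S(\Pi,r)$. For each one which contains a point defined by a de Rham $\ZZ_p$-local system, choose one such local system. Call these $L_1,\dots,L_N$, and let $K'$ be the field $K^{(r)}$ of Lemma~\ref{L:minkowski}(b).

Now let $y$ be as in the statement, and let $\rho$ correspond to a de Rham $\ZZ_p$-local system of rank $r$. It lies in the same subset $S^\circ$ as the representation $\rho_i$ corresponding to some $L_i$. By the choice of $K'$, both $\rho_{i,x}$ and $\rho_x$ are semistable over $K''$. The first map in \eqref{eq:sandwich} shows that $\calP_{\rho_i}$ is semistable at $y$. Hence so is $\calP_\rho$, and the second map in \eqref{eq:sandwich} shows that $\rho$ is semistable at $y$.
\end{proof}

\begin{remark}
By Theorem~\ref{T:BC}(b), a cover which makes one member of a connected rigid analytic family of de Rham local systems pointwise semistable does the same for all members. Our results therefore apply to such families. This gives a pointwise answer to the question about arithmetic families raised in \cite[\S 3.2]{kedlaya} (where it is attributed to Tong) and in \cite[\S 1.3]{dmy}.
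\end{remark}

\subsection{Algebraic varieties}

The following approximation argument is in the spirit of the one used for curves in \cite{dmy}; compare also \cite[Remark~1.3]{du}.

\begin{lemma} \label{L:approx}
Let $F$ be a dense subfield of $K$, let $\overline{X}$ be a smooth projective variety over $F$, and let $\Sigma$ be a finite set of closed points of $\overline{X}$. Let $\{W_j \to \overline{X}_K^{\ana}\}$ be a jointly surjective family of \'etale morphisms. Then there exist a Zariski open subset $U \supseteq \Sigma$ and a finite \'etale surjection $Y \to U$ such that for every $K'$, the image in $\overline{X}(K')$ of every point of $Y(K')$ lifts to some $W_j(K')$.
\end{lemma}
\begin{proof}
Fix a point $x \in \overline{X}_K^{\ana}$. Choose an affine open $\Spec A$ of $\overline{X}$ containing $\Sigma$ and the image of $x$. The point $x$ has a basis of rational affinoid neighborhoods $N$ for which $A[1/g]$ is dense in $\calO(N)$ for some $g \in A$ invertible on $N$. Adding a small element of $F$ to $g$, we may ensure that $g$ does not vanish at any point of $\Sigma$.

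An \'etale morphism is locally an open immersion followed by a finite \'etale morphism \cite[Lemma~2.2.8]{huber}. Hence for $N$ small enough, there is a finite \'etale $V \to N$ with an open subspace which surjects onto $N$ and maps to some $W_j$ over $\overline{X}_K^{\ana}$. The local ring at $x$ has infinite residue field, so after shrinking $N$ we may write $\calO(V) = \calO(N)[T]/(P)$ with $P$ monic.

Choose a monic $P' \in A[1/g][T]$ of the same degree, close to $P$. The coefficients of $P$ are bounded on $N$ and its discriminant is a unit. By Hensel's lemma, if $P'$ is close enough, then at every $K'$-point of $N$ where $P'$ splits into linear factors over $K'$, so does $P$. We may also arrange that $P'$ is separable at each point of $\Sigma$. For this, fix a separable monic $Q \in F[T]$ of the same degree and replace $P'$ with $(1-\lambda)P' + \lambda Q$, where $\lambda \in F$ is small and avoids finitely many values.

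Let $U_x \supseteq \Sigma$ be the open subset of $\Spec A[1/g]$ where $P'$ is separable, and let $Y_x \to U_x$ be the finite \'etale cover parametrizing orderings of the roots of $P'$. If a $K'$-point of $Y_x$ maps into $N$, then all points of $V$ over its image are $K'$-rational, so its image lifts to $W_j(K')$.

Since $\overline{X}_K^{\ana}$ is quasicompact, it is covered by the neighborhoods $N$ of finitely many points $x$. Let $U$ be the intersection of the corresponding $U_x$, and let $Y$ be the fiber product over $U$ of the corresponding $Y_x$.
\end{proof}

\begin{prop} \label{P:single}
Let $F$ be a dense subfield of $K$, let $X$ be a smooth affine variety over $F$, and let $\Sigma$ be a finite set of closed points of $X$. Let $L$ be a local system on $X$ whose pullback to $X_K$ is de Rham. Then there exist a Zariski open subset $U \supseteq \Sigma$ and a finite \'etale surjection $Y \to U$ such that $L$ is pointwise semistable on $Y_K$.
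\end{prop}
\begin{proof}
Let $X' \to X$ be a finite \'etale cover trivializing $L/p^2$, and let $\Sigma'$ be the preimage of $\Sigma$. Choose a smooth projective compactification $\overline{X}'$ of $X'$ with strict normal crossings boundary. The monodromy of $L$ along the boundary is quasi-unipotent and trivial modulo $p^2$, hence unipotent. Apply Lemma~\ref{L:approx} to $\Sigma'$ and the \'etale covering of $(\overline{X}'_K)^{\ana}$ given by Theorem~\ref{T:log}. This yields an open $U' \subseteq X'$ containing $\Sigma'$ and a finite \'etale surjection $Y' \to U'$ such that $L$ is pointwise semistable on $Y'_K$. Let $U$ be the complement in $X$ of the image of $X' \setminus U'$, and let $Y$ be the preimage of $U$ in $Y'$.
\end{proof}

\begin{theorem} \label{T:algebraic}
Let $X$ be a variety over $K$ and let $r$ be a positive integer.
\begin{enumerate}
\item[(a)] If $X$ is smooth, then every point of $X$ has a Zariski open neighborhood $U$ admitting a finite \'etale surjection $Y \to U$ such that every de Rham $\ZZ_p$-local system of rank $r$ on $X$ is pointwise semistable on $Y$.
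\item[(b)] In general, there is a finite surjective morphism $Y \to X$ such that every de Rham $\ZZ_p$-local system of rank $r$ on $X$ is pointwise semistable on $Y$.
\end{enumerate}
\end{theorem}
\begin{proof}
For (a), it suffices to treat a closed point, and we may assume that $X$ is affine. Choose $K'$ and $L_1,\dots,L_N$ as in Proposition~\ref{P:test}. Apply Proposition~\ref{P:single} over $K'$ to $L_1 \oplus \cdots \oplus L_N$, with $\Sigma$ the preimage of the given point. Then shrink the resulting open subset of $X_{K'}$ to the preimage of an open subset of $X$.

For (b), we show by noetherian induction on a reduced closed subscheme $Z \subseteq X$ that some finite surjective $Y \to X$ has the desired property at all points lying over $Z$. Suppose that $Z$ is nonempty. By (a), there is an affine open $O \subseteq X$ such that $O \cap Z$ is nonempty and has a finite \'etale cover on which all of the local systems in question are pointwise semistable. After shrinking $O$, this cover is defined by a monic polynomial. Lifting the coefficients to $O$ extends it to a finite surjective morphism $Y_O \to O$.

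By Zariski's main theorem, $Y_O$ is the preimage of $O$ in a finite $X$-scheme. The disjoint union of that scheme with $X \setminus O$ is finite and surjective over $X$, and has the desired property over $O \cap Z$. Its fiber product with the cover supplied by the induction hypothesis for $Z \setminus O$ has the desired property over $Z$.
\end{proof}

\begin{cor} \label{C:number field}
Let $X$ be a smooth variety over a number field $F$, and let $L$ be a $\ZZ_p$-local system on $X$ which is de Rham on $X_{F_v}$ for all places $v$ above $p$. Then $X$ is covered by Zariski open subsets $U$ admitting finite \'etale surjections $Y \to U$ such that for every closed point $y \in Y$, the representation $L_y$ is semistable at every finite place of $F(y)$.
\end{cor}
\begin{proof}
Near a given closed point, apply Proposition~\ref{P:single} with $K = F_v$ for each $v$ above $p$. Take the fiber product of the resulting covers with a cover trivializing $L/p^2$. A place of $F(y)$ above $v$ is a closed point of $Y_{F_v}$, so $L_y$ is semistable there. At a finite place not above $p$, inertia acts quasi-unipotently \cite[Appendix]{serre-tate} and trivially modulo $p^2$, hence unipotently.
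\end{proof}

\subsection{The conjecture of Liu and Zhu}

\begin{defn}
A variety $X$ over $K$ has \emph{good reduction} if it is the generic fiber of $\calX \setminus \calD$ for some smooth proper $\frako_K$-scheme $\calX$ and some relative normal crossings divisor $\calD$.
\end{defn}

To apply Theorem~\ref{T:small}, we must make the monodromy unipotent without losing good reduction, so we cannot trivialize $L/p^2$. Instead we reduce the topological monodromy group modulo another prime, as in the usual proof of Selberg's lemma.

\begin{lemma} \label{L:neat}
Let $X$ be a smooth geometrically connected variety over $K$, and let $L$ be an $\frako_E$-local system on $X$ of rank $r < [E(\mu_p):E]$. Then there is a finite \'etale Galois cover $Y \to X_{\overline{K}}$ of degree prime to $p$ such that $L$ has unipotent monodromy along the boundary of every normal crossings compactification of $Y$.
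\end{lemma}
\begin{proof}
Fix an isomorphism $\overline{K} \cong \CC$. The topological fundamental group $\Gamma$ of $X(\CC)$ is finitely generated, so $L$ defines a homomorphism $\Gamma \to \GL_r(A)$ for some finitely generated subring $A$ of $E$. Let $F$ be the algebraic closure of $\QQ$ in the fraction field of $A$; it is a number field contained in $E$. After enlarging $A$ within its fraction field, we may assume that $A$ contains $\frako_F$. Then $\Spec A \to \Spec \frako_F$ has geometrically irreducible generic fiber. By the Lang--Weil estimate, all but finitely many of its closed fibers have rational points.

Choose $M$ so that every root of unity of degree at most $r$ over $E$ has order dividing $M$. The group $\Gal(F(\mu_p)/F)$ is cyclic of order at least $[E(\mu_p):E] > r$. By the Chebotarev density theorem, infinitely many primes of $F$ of degree one have Frobenius generating this group. We thus obtain a prime $\ell \nmid pM$, of multiplicative order greater than $r$ modulo $p$, and a ring homomorphism $A \to \FF_\ell$. The order of $\GL_r(\FF_\ell)$ is then prime to $p$. Let $Y$ be the cover corresponding to the kernel of $\Gamma \to \GL_r(\FF_\ell)$.

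A loop around a boundary divisor of $Y$ defines a quasi-unipotent element of $\GL_r(A)$ which reduces to the identity in $\GL_r(\FF_\ell)$. Its eigenvalues are $M$-th roots of unity, and they reduce to $1$ modulo a prime of $A[\mu_M]$ of residue characteristic $\ell$. Since $\ell \nmid M$, they are all equal to $1$.
\end{proof}

\begin{theorem} \label{T:good}
Let $X$ be a variety over $K$ with good reduction.
\begin{enumerate}
\item[(a)] Every de Rham $\frako_E$-local system on $X$ of rank less than $[E(\mu_p):E]$ becomes pointwise semistable on a finite \'etale cover of $X$.
\item[(b)] There is a single finite \'etale cover of $X$ on which all de Rham $\ZZ_p$-local systems of rank at most $p-2$ are pointwise semistable.
\end{enumerate}
\end{theorem}
\begin{proof}
We are free to enlarge $K$, so we may assume that $X$ is geometrically connected. For (a), let $L$ be the given local system and choose $Y$ as in Lemma~\ref{L:neat}. The prime-to-$p$ fundamental groups of the geometric fibers of $\calX \setminus \calD$ agree \cite[Expos\'e~XIII]{sga1}. Hence after enlarging $K$, the cover $Y$ descends to $K$ and extends to a finite \'etale cover $\calY^\circ$ of $\calX \setminus \calD$.

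By Abhyankar's lemma, the normalization of $\calX$ in $\calY^\circ$ is Kummer \'etale over $(\calX,\calD)$. It is therefore logarithmically smooth over $\frako_K$, where the base carries the trivial logarithmic structure. By toroidal resolution \cite{niziol}, it admits a logarithmic blowup $\calY$ which is smooth and proper over $\frako_K$, and in which the complement of $\calY^\circ$ is a relative normal crossings divisor. By the choice of $Y$, the monodromy of $L$ along this divisor is unipotent. Since $\calY$ is proper, every closed point of $Y$ lies in the generic fiber of its $p$-adic completion. Theorem~\ref{T:small} now shows that $L$ is pointwise semistable on $Y_{K_1}$ for some $K_1$.

For (b), apply (a) to each of the finitely many local systems provided by Proposition~\ref{P:test} for $r = 1,\dots,p-2$, and take the fiber product of the resulting covers.
\end{proof}

\begin{cor}
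Let $X$ be a smooth variety over a number field $F$ and let $r$ be a positive integer. Then for all but finitely many primes $p$ and all places $v$ above $p$, there is a finite \'etale cover of $X_{F_v}$ on which every de Rham $\ZZ_p$-local system of rank $r$ on $X_{F_v}$ is pointwise semistable.
\end{cor}
\begin{proof}
A normal crossings compactification of $X$ spreads out over $\frako_F[1/n]$ for some $n$. Apply Theorem~\ref{T:good} for $p \nmid n$ with $p \geq r+2$.
\end{proof}

\begin{remark} \label{R:limits}
In general, one cannot take the cover in Theorem~\ref{T:algebraic} to be an extension of the base field \cite{lawrence-li}. Outside the range of Theorem~\ref{T:good}, we have not shown that it can be taken finite \'etale over all of $X$. The loss occurs in Lemma~\ref{L:approx}, where approximation introduces a branch divisor. This divisor can be moved off any finite set of points, but our argument does not remove it.
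\end{remark}

\end{document}
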